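\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}

\title{Tight approximability of the fastest mixing time of a graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a connected graph on $n$ vertices, we seek the symmetric Markov chain on its edges with the smallest mixing time. Maximizing the spectral gap by semidefinite programming, as proposed by Boyd, Diaconis, and Xiao, solves this problem within a factor $O(\log n)$. We show that the best factor achievable in polynomial time is
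\[
\Theta(\log n),\qquad \Theta(\log n/\log\log n),\qquad \Theta(\log\log n)
\]
for mixing in total variation, in relative entropy, and in the uniform norm, respectively. The first two lower bounds assume $\mathsf{P}\neq\mathsf{NP}$, the third assumes $\mathsf{NP}\not\subseteq\mathsf{DTIME}(N^{O(\log N)})$, and all three hold for graphs of maximum degree three.

Thus no efficiently computable graph parameter estimates the fastest total variation mixing time more accurately than the optimal spectral gap, while for uniform mixing the spectral guarantee can be improved exponentially.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be a connected graph on $n\geq 16$ vertices, and let $\cM(G)$ be the set of symmetric stochastic $V\times V$ matrices whose off-diagonal entries vanish outside $E$. Each $P\in\cM(G)$ defines a reversible chain for which the uniform measure is stationary. The Fastest Mixing Markov Chain problem of Boyd, Diaconis, and Xiao \cite{BDX} asks for the member of $\cM(G)$ that approaches this measure most quickly.

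Expectations $\E f$, inner products, and norms $\|f\|_p$ of functions on $V$ are taken with respect to the uniform probability measure. We write $X\lesssim Y$ if $X\leq CY$ for an absolute constant $C$. Let $k_t^x:=nP^t(x,\cdot)$ be the density at time $t$ of the chain started at $x$. For a density $k$, put $\Ent(k):=\E[k\log k]$.

\begin{definition}[Fastest mixing time]
The total variation, entropy, and uniform mixing times of $P$ are
\begin{align*}
\tau_{\TV}(P)&:=\min\{t:\|k_t^x-1\|_1\leq 1/2\text{ for all }x\},\\
\tau_{\Ent}(P)&:=\min\{t:\Ent(k_t^x)\leq 1/4\text{ for all }x\},\\
\tau_{\infty}(P)&:=\min\{t:\|k_t^x-1\|_\infty\leq 1/2\text{ for all }x\}.
\end{align*}
For $\dd\in\{\TV,\Ent,\infty\}$, set $\tau^*_{\dd}(G):=\min_{P\in\cM(G)}\tau_{\dd}(P)$.
\end{definition}

The three distances are non-increasing in $t$, and $\tau_\infty$ is the largest of the three times.

Most work on the problem replaces the mixing time by a proxy. Let $\gamma(P)$ be one minus the second largest eigenvalue modulus of $P$, and let $\gamma^*(G)$ be its maximum over $\cM(G)$. This maximum is the value of a semidefinite program \cite{BDX}, and by now it is well understood geometrically. Following Roch \cite{Roch} and Olesker-Taylor and Zanetti \cite{OZ}, it was shown by Jain, Pham, and Vuong \cite{JPV}, and independently by Kwok, Lau, and Tung \cite{KLT}, that
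\[
\Psi^*(G)^2/\log\Delta\lesssim\gamma^*(G)\lesssim\Psi^*(G),
\]
where $\Psi^*(G)$ is the vertex conductance and $\Delta$ is the maximum degree. The proxy is tied to the original objective by the classical estimate
\begin{equation}\label{eq:spectral}
1/\gamma(P)\lesssim\tau_{\dd}(P)\lesssim(\log n)/\gamma(P),
\end{equation}
so a chain of maximum gap is within a factor $O(\log n)$ of the fastest one. Can an efficient algorithm do better? To our knowledge, neither a better ratio nor any hardness of approximation has been published. We determine the answer up to a constant factor for each of the three distances. Define
\[
\rho_{\TV}(n):=\log n,\qquad \rho_{\Ent}(n):=\frac{\log n}{\log\log n},\qquad \rho_\infty(n):=\log\log n.
\]

\begin{theorem}\label{thm:alg}
Let $\dd\in\{\TV,\Ent,\infty\}$. There is a deterministic polynomial-time algorithm which, given $G$, returns $P\in\cM(G)$ with
\[
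\tau_{\dd}(P)\leq\tau_\infty(P)\lesssim\rho_{\dd}(n)\,\tau^*_{\dd}(G).
\]
\end{theorem}

A better analysis of the semidefinite program could not give this result for uniform mixing.

\begin{example}
Join a vertex $z$ to a leaf $x$ and to all vertices of two disjoint cliques of size $r$, so that $n=2r+2$. For $P\in\cM(G)$, write $p=P(z,x)$ and $q=(1-p)/(2r)$. The test function equal to $1$ on one clique, $-1$ on the other, and $0$ elsewhere shows that $\gamma(P)\leq q$.

Let $P_p$ be the chain that gives weight $p$ to $zx$ and weight $q$ to every other edge at $z$, and whose entries within each clique, including the diagonal, equal $(1-q)/r$. Apart from $1$, $1-q$, and $0$, its eigenvalues are the roots of
\[
\lambda^2-(1-p-q)\lambda-q(1-p)^2-p^2(1-q).
\]
These lie in $[-p,1-q]$ if $p\geq q$. Taking $p=1/r$, we deduce that every chain of maximum gap has $P(z,x)\leq 1/r$. Such a chain satisfies $P^t(x,x)\geq(1-1/r)^t$, and hence $\tau_\infty(P)\gtrsim n\log n$. For $p=1/2$, on the other hand, both roots have modulus at most $0.81$, and the normalized eigenfunction of $1-q$ is bounded. Therefore $\tau_\infty^*(G)\lesssim n$.
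\end{example}

\subsection{Hardness of approximation}

Our second theorem shows that all three ratios in Theorem \ref{thm:alg} are optimal.

\begin{theorem}\label{thm:hard}
There is an absolute constant $c>0$ such that the following hold for graphs of maximum degree three.
\begin{enumerate}[(a)]
\item It is $\mathsf{NP}$-hard to approximate $\tau^*_{\TV}(G)$ within a factor $c\log n$.
\item It is $\mathsf{NP}$-hard to approximate $\tau^*_{\Ent}(G)$ within a factor $c\log n/\log\log n$.
\item It is $\mathsf{NP}$-hard to approximate $\tau^*_\infty(G)$ within any constant factor. No polynomial-time algorithm approximates it within a factor $c\log\log n$ unless $\mathsf{NP}\subseteq\mathsf{DTIME}(N^{O(\log N)})$.
\end{enumerate}
These statements apply both to estimating the optimum and to finding a chain.
\end{theorem}

\begin{remark}
One might hope to remove the logarithm in \eqref{eq:spectral} by replacing $1/\gamma^*(G)$ with a finer geometric parameter. By (a), if $\mathsf P\neq\mathsf{NP}$, then no parameter computable in polynomial time reduces it to $o(\log n)$, even when $\Delta=3$. We do not know whether the full bound in (c) follows from $\mathsf P\neq\mathsf{NP}$ alone.

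For reversible chains, the separation mixing time is within a constant factor of $\tau_{\TV}$, and the $L^p$ mixing time for any fixed $p>1$ is within a constant factor of $\tau_\infty$ (see \cite{LP,HP}). The two theorems therefore give the thresholds for these distances as well.
\end{remark}

\subsection{Related work}

Diaconis and Saloff-Coste \cite{DSC} showed that the log-Sobolev constant of a given reversible chain in continuous time determines its $L^2$ mixing time within a factor $O(\log\log n)$. Optimizing this constant was already suggested in \cite{BDX}, without an efficient algorithm. The estimates behind Theorem \ref{thm:alg} are discrete-time variants of the spectral profile bounds of Goel, Montenegro, and Tetali \cite{GMT}, whose precision for uniform mixing was determined by Kozma \cite{Kozma}. Related bounds for entropy are due to Hermon and Peres \cite{HP}. We turn these estimates into an algorithm by the round-or-cut method (see, e.g., \cite{CFLP}), which avoids computing the profile.

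Fill and Kahn \cite{FK} identified chains that are fastest in senses stronger than the spectral one on special graphs, such as paths. Ding and Peres \cite{DP} and Hermon \cite{Hermon} showed that changing edge weights by bounded factors can change mixing times by unbounded factors. As in their examples and in \cite{Kozma}, our slow chains accumulate many delays in succession. The point of our reduction is to force these delays for \emph{every} choice of weights when a formula is far from satisfiable. In the satisfiable case we speed up the chain by deleting edges, in the spirit of Roughgarden's hardness results for Braess's paradox \cite{Rough}. Hardness within every constant factor was recently announced for uniform sparsest cut \cite{OpenAI} and related width parameters \cite{Bonnet}. We do not use these results; the only hardness result we need is the PCP theorem.

\section{Proof of Theorem \ref{thm:alg}}\label{sec:alg}

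Fix $\dd$. It enters both proofs through the following weight $\omega=\omega_{\dd}$ on the positive integers:
\[
\omega_{\TV}(j):=1,\qquad \omega_{\Ent}(j):=1+\lfloor\log_2 j\rfloor,\qquad \omega_\infty(j):=j.
\]
Note that $1\leq\omega(j)\leq j$. Let $\cJ$ be the set of powers of two in $[1,\log_2 n]$. Then
\begin{equation}\label{eq:rho}
\sum_{j\in\cJ}j/\omega(j)\lesssim\rho_{\dd}(n).
\end{equation}
We will also use two standard facts. First, for each of the three distances,
\begin{equation}\label{eq:pinsker}
\|k_t^x-1\|_1\leq 1/\sqrt2\qquad\text{whenever }t\geq\tau_{\dd}(P);
\end{equation}
for entropy this is Pinsker's inequality. Second, symmetry of $P$ gives
\begin{equation}\label{eq:double}
|k_{2t}^x(y)-1|=|\langle k_t^x-1,k_t^y-1\rangle|\leq\max_z\|k_t^z-1\|_2^2.
\end{equation}

\begin{definition}\label{def:contract}
Let $T\geq1$. A matrix $P\in\cM(G)$ is \emph{$T$-contracting} if
\begin{enumerate}[(i)]
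\item $\|Pf\|_2\leq e^{-1/T}\|f\|_2$ whenever $\E f=0$, and
\item $\|Pf\|_2\leq e^{-\omega(j)/T}\|f\|_2$ whenever $j\geq1$ and $f$ is supported on at most $2^{-j}n$ vertices.
\end{enumerate}
\end{definition}

These conditions are convex in $P$. The next lemma shows that they are necessary for fast mixing.

\begin{lemma}\label{lem:necessary}
If $\tau$ is an integer with $\tau\geq\tau_{\dd}(P)$, then $P$ is $20\tau$-contracting.
\end{lemma}

\begin{proof}
Let $\varphi$ be a mean-zero eigenfunction with eigenvalue $\lambda$, and let $x$ maximize $|\varphi|$. Since $\lambda^\tau\varphi(x)=\E[(k_\tau^x-1)\varphi]$, we get $|\lambda|^\tau\leq1/\sqrt2$ from \eqref{eq:pinsker}. This implies (i).

Next, let $\|f\|_2=1$, with $f$ supported on a set $A$ of at most $2^{-j}n$ vertices. Then $(\E f)^2\leq1/2$, so
\[
\langle f,P^{2\tau}f\rangle\leq(\E f)^2+\tfrac12\big(1-(\E f)^2\big)\leq\tfrac34.
\]
The norm of a symmetric non-negative matrix is at most its largest row sum, so we also have $\langle f,P^{2\tau}f\rangle\leq\max_xP^{2\tau}(x,A)$. If $\dd=\infty$, this is at most $\frac32\cdot2^{-j}$. If $\dd=\Ent$, the data processing inequality for the partition $\{A,V\setminus A\}$ gives
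\[
P^{2\tau}(x,A)\leq\frac{\Ent(k^x_{2\tau})+\log2}{j\log2}\leq\frac3{2j}.
\]
In each case, these bounds yield $\langle f,P^{2\tau}f\rangle\leq e^{-\omega(j)/10}$. Finally, $\|Pf\|_2^{2\tau}\leq\langle f,P^{2\tau}f\rangle$ by the spectral theorem and Jensen's inequality, which proves (ii).
\end{proof}

For the converse, it is enough to check a short list of functions determined by $P$. Put
\[
t_0(T):=\Big\lceil T\Big(3+2\sum_{j\in\cJ}j/\omega(j)\Big)\Big\rceil.
\]
By \eqref{eq:rho}, $t_0(T)\lesssim\rho_{\dd}(n)T$. By Markov's inequality, $(k_t^x-2^j)_+$ is supported on at most $2^{-j}n$ vertices.

\begin{lemma}\label{lem:sufficient}
Suppose that for all $x\in V$, $t\leq t_0(T)$, and $j\in\cJ$, inequality (i) of Definition \ref{def:contract} holds for $f=k_t^x-1$, and inequality (ii) holds for $j$ and $f=(k_t^x-2^j)_+$. Then $\tau_\infty(P)\leq2t_0(T)$.
\end{lemma}

\begin{proof}
Fix $x$, and write $k_t=k_t^x$ and $D_t=\|k_t\|_2^2$. For every function $g$,
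\[
\|g\|_2^2-\|Pg\|_2^2=\frac1{2n}\sum_{y,z}P^2(y,z)(g(y)-g(z))^2.
\]
The right side does not increase when $g=k_t$ is replaced by $f=(k_t-2^j)_+$. Also, $f^2\geq k_t^2-2^{j+1}k_t$ pointwise. Hence
\[
D_t-D_{t+1}\geq\big(1-e^{-2\omega(j)/T}\big)\|f\|_2^2\geq\big(1-e^{-2\omega(j)/T}\big)(D_t-2^{j+1}),
\]
or equivalently, $D_{t+1}-2^{j+1}\leq e^{-2\omega(j)/T}(D_t-2^{j+1})$.

Consequently, if $D_t\leq3\cdot2^{2j}$, then after another $\lceil Tj/\omega(j)\rceil\leq 2Tj/\omega(j)$ steps it is at most $3\cdot2^j$. Initially $D_0=n\leq2^{2j}$ for the largest $j\in\cJ$. Running through $\cJ$ in decreasing order brings $D_t$ down to at most $6$. By (i), another $\lceil2T\rceil$ steps give $\|k_t-1\|_2^2\leq5e^{-4}<1/2$. We have used at most $t_0(T)$ steps, and \eqref{eq:double} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
The idea is that we never need to certify that a chain is contracting. Either the current chain mixes quickly, which can be checked directly, or Lemma \ref{lem:sufficient} supplies a linear inequality separating it from an optimal chain.

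Let $L$ be the Laplacian of $G$. Its second smallest eigenvalue is at least $n^{-2}$, so the chain $I-L/(2n)$ shows that $\tau^*_{\dd}(G)\leq n^4$. We run the following procedure for $\tau=1,2,\dots,n^4$ and return its first output.

Set $T=40\tau$, and maintain a list of linear inequalities, initially empty. In each round, compute the matrix $P\in\cM(G)$ of least Frobenius norm that satisfies the list. This is a convex quadratic program, which can be solved exactly in polynomial time \cite{KTK}. If it is infeasible, move to the next $\tau$. If $\tau_\infty(P)\leq2t_0(T)$, output $P$.

Otherwise, one of the polynomially many functions $f$ in Lemma \ref{lem:sufficient} satisfies $\|Pf\|_2>e^{-a}\|f\|_2$, where $a$ is the corresponding exponent $1/T$ or $\omega(j)/T$. Let $u$ and $v$ be the Euclidean unit vectors in the directions of $f$ and $Pf$. Every $20\tau$-contracting matrix $X$ satisfies
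\[
v^{\mathsf T}Xu\leq e^{-2a}.
\]
Since $1/(40n^4)\leq a\leq(\log_2n)/40$, the matrix $P$ violates this inequality by at least $e^{-a}-e^{-2a}\geq\delta:=n^{-7}$. Working to precision $n^{-O(1)}$, we can therefore find an inequality $\operatorname{tr}(Y^{\mathsf T}X)\leq\theta$, with $\|Y\|_F\leq1$ and $O(\log n)$-bit coefficients, which holds for all $20\tau$-contracting $X$ and which $P$ violates by at least $\delta/2$. Add it to the list.

The next minimizer $P'$, if there is one, satisfies $\|P'-P\|_F\geq\delta/2$. It belongs to the convex set over which $P$ had least norm, so $\|P'\|_F^2\geq\|P\|_F^2+\delta^2/4$. As stochastic matrices have squared Frobenius norm at most $n$, there are $O(n/\delta^2)$ rounds for each $\tau$, and the total running time is polynomial.

When $\tau=\tau^*_{\dd}(G)$, Lemma \ref{lem:necessary} shows that an optimal chain satisfies every inequality on the list. The program is then always feasible, and the procedure produces an output. Hence the first output occurs at some $\tau\leq\tau^*_{\dd}(G)$, and it satisfies $\tau_\infty(P)\leq2t_0(40\tau)\lesssim\rho_{\dd}(n)\tau^*_{\dd}(G)$.
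\end{proof}

\section{Hardness of approximation: Proof of Theorem \ref{thm:hard}}

We use the PCP theorem in the following form.

\begin{theorem}[\cite{AS,ALMSS}]\label{thm:pcp}
There is an absolute constant $\eps\in(0,1/2)$ for which it is $\mathsf{NP}$-hard, given a CNF formula with $m$ clauses of three literals each, to distinguish the case that it is satisfiable from the case that every assignment violates at least $\eps m$ clauses.
\end{theorem}

In the latter case we call the formula \emph{$\eps$-far}. Fix a formula with $m$ clauses and $\nu\leq3m$ variables, a distance $\dd$ with weight $\omega$, and an integer $B\geq1$. We require $B=1$ unless $\dd=\infty$. Define
\[
j_B:=\lceil\log_2(100m)\rceil,\qquad j_b:=4^{B-b}j_B\quad(1\leq b\leq B),\qquad J:=j_1.
\]

\begin{proposition}\label{prop:reduction}
In time $2^{O(J)}$, one can construct an integer $T$ and a connected graph $G$ of maximum degree three, with $\log n\asymp J$, such that:
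\begin{enumerate}[(a)]
\item if the formula is $\eps$-far, then $\tau^*_{\dd}(G)\gtrsim T\sum_{b=1}^Bj_b/\omega(j_b)$;
\item if the formula is satisfiable, then $\tau^*_{\dd}(G)\lesssim T$.
\end{enumerate}
\end{proposition}

Here is an outline of the proof. In order to mix, the chain has to reach a distinguished vertex, and the expected time to do so behaves like a voltage created by a unit current source at every other vertex. We build a gadget containing a fast lane and many large traps. A route along the lane encodes an assignment. The traps of a satisfied clause can discharge their current through a side exit without touching the route, whereas those of a violated clause must discharge into it. If a constant fraction of the clauses are violated, this raises the voltage at the entrance by about the escape time from a trap. Arranging the gadgets in a binary tree makes these delays add up over order $\log n$ levels. Because the fraction is constant, it is enough to double the size of the traps from one level to the next, and this keeps the graph small.

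\subsection{The construction}

Let $M\geq 2$ be a power of two, and let $S\geq mM$. A \emph{trap} consists of a vertex, called its \emph{head}, joined to the root of a complete binary tree with $M-1$ vertices. A \emph{wire} is a path with $\lceil S/M\rceil$ edges. The gadget $\Gamma(M,S)$ has the following parts.

\begin{itemize}
\item \emph{The lane.} For each variable $x_i$, take vertices $\alpha_i,\beta_i$ and two internally disjoint paths from $\alpha_i$ to $\beta_i$, called the \emph{rails} of $x_i$ and $\neg x_i$. The interior of the rail of a literal consists of one \emph{spare} vertex, followed by two consecutive vertices $u_\sigma,u'_\sigma$ for each occurrence $\sigma$ of that literal in the formula. Add the edges $\beta_i\alpha_{i+1}$ for $i<\nu$. The vertex $\alpha_1$ is the \emph{entrance}.

\item \emph{The clause parts.} For each clause, take a \emph{centre} vertex and three traps, one for each occurrence $\sigma$ in the clause. Join the head of the trap of $\sigma$ by wires to the centre and to $u_\sigma$. The part of the clause comprises the centre, the three traps, and the interiors of the six wires.

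\item \emph{The drain.} Take a path with $3m$ vertices, one for each occurrence. For each occurrence $\sigma$, take a further trap, and join its head by wires to $u'_\sigma$ and to the drain vertex of $\sigma$.

\item \emph{The outlet.} This is a path with $\lceil S/(mM)\rceil$ edges from $\beta_\nu$ to a vertex called the \emph{main exit}.
\end{itemize}
Finally, the last vertex of the drain is joined by an edge to a vertex called the \emph{side exit}. The two exits are not counted as vertices of the gadget.

Now set
\[
M_1:=2^{19J},\qquad M_{b+1}:=2^{12j_b}M_b,\qquad T:=2^{3J}M_{B+1},\qquad S_b:=T/\omega(j_b).
\]
Since $\sum_{b'\geq b}j_{b'}\leq\frac43j_b$, we have
\begin{equation}\label{eq:params}
M_{B+1}\leq2^{16j_b}M_b,\qquad T\leq M_1^2,\qquad S_b\geq4^JM_{B+1}.
\end{equation}

For $1\leq b\leq B$, \emph{block $b$} consists of a complete binary tree of gadgets and a path called the \emph{collector}. Level $\ell\in\{1,\dots,j_b\}$ of the tree has $2^{\ell-1}$ copies of $\Gamma(2^\ell M_b,S_b)$. For $\ell<j_b$, the exits of a gadget on level $\ell$ are the entrances of its two children. The $2^{j_b}$ exits of the last level are the vertices of the collector. Let $o_{b-1}$ be the entrance of the gadget on level $1$.

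\emph{Block $B+1$} is a complete binary tree with $M_{B+1}-1$ vertices and root $o_B$. We obtain $G$ by joining one end of the collector of block $b$ to $o_b$, for each $b\leq B$. This graph is connected and has maximum degree three. Let $A_b$ be the union of blocks $1,\dots,b$, with $A_0=\emptyset$. For $1\leq b\leq B$, the only vertex outside $A_b$ with a neighbour in $A_b$ is $o_b$.

We record some bounds on sizes. By \eqref{eq:params}, each wire and outlet on level $\ell$ has at most $2^{1-\ell}M_1$ edges. A gadget has $6m$ traps, $12m$ wires, one outlet, and at most $22m$ other vertices. So each of our copies of $\Gamma(M,S)$ has at most $14mM$ vertices, and block $b\leq B$ has at most $10m4^{j_b}M_b$. As $2^{j_b}\geq100m$, induction gives
\begin{equation}\label{eq:sizes}
|A_b|\leq2^{3j_b}M_b=2^{-9j_b}M_{b+1}\quad(1\leq b\leq B),\qquad M_{B+1}\leq n\leq2M_{B+1}.
\end{equation}
In particular, $\log n\asymp J$, and block $B+1$ contains at least half of all vertices. Call an edge \emph{short} if it does not lie in a trap, a wire, an outlet, or block $B+1$. Each gadget accounts for at most $24m$ short edges, so there are at most $\sum_b25m2^{j_b}\leq4^J$ in total.

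\subsection{Soundness}

Assume that the formula is $\eps$-far. Let $P\in\cM(G)$ have finite mixing time, so that it is irreducible. Let $h(y)$ be the expected time to hit $o_B$ from $y$, and call $P(y,z)(h(y)-h(z))$ the \emph{current} from $y$ to $z$. Current is antisymmetric, and the total current leaving any $y\neq o_B$ equals $1$. This has three consequences.

\begin{enumerate}[(F1)]
\item The total current leaving a set $D$ with $o_B\notin D$ is $|D|$.
\item From every vertex there is a path to $o_B$ along which $h$ strictly decreases. Hence, if $o_B\notin D$, then on $D$ the function $h$ is at least its minimum over the outside neighbours of $D$.
\item If the first edge of a wire or outlet, read from either end, carries current at least $I>0$, then so does every later edge. Since the entries of $P$ are at most $1$, the function $h$ then drops by at least $I$ across each edge.
\end{enumerate}

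\begin{lemma}\label{lem:gadget}
Consider a copy of $\Gamma(M,S)$ in $G$ with entrance $e$, and let $h_0$ be the smaller of the values of $h$ at its exits. Suppose that the neighbour of $e$ outside the gadget, if there is one, has value at least $h(e)$. Then $h(e)\geq h_0+\eps S$.
\end{lemma}

\begin{proof}
Fix a strictly decreasing path from $e$ to $o_B$. By hypothesis it leaves the gadget through an exit, so $h(e)>h_0$. All outside neighbours of the gadget thus have value at least $h_0$, and (F2) gives $h\geq h_0$ throughout the gadget. We may assume that $h(e)<h_0+S/2$, as otherwise there is nothing to prove.

By (F1), the currents leaving a trap along its two wires sum to $M$, so one of them is at least $M/2$. By (F3), the head $w$ of every trap satisfies
\[
h(w)\geq h_0+S/2>h(e).
\]
Our decreasing path therefore contains no head of this gadget. Every wire ends at a head, so the path follows the lane from $\alpha_1$ to $\beta_\nu$, traversing one rail for each variable. Consider the assignment that makes the literals of these rails false. It violates at least $\eps m$ clauses.

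Let $D$ consist of the parts of the violated clauses, together with all lane vertices $y$ with $h(y)<h(e)$. For each violated clause, the three vertices $u_\sigma$ lie on the decreasing path and so belong to $D$. Hence every edge leaving $D$ starts at a lane vertex $y\neq e$. Such an edge is of one of three kinds.
\begin{itemize}
\item It leads to another lane vertex, whose value is at least $h(e)>h(y)$.
\item It is the first edge of a wire from $y$ to a head $w$. By (F2), $h\geq\min\{h(y),h(w)\}=h(y)$ on this wire.
\item It is the first edge of the outlet.
\end{itemize}
Edges of the first two kinds carry non-positive current out of $D$. By (F1), the first edge of the outlet carries current at least $|D|\geq3\eps mM$. Now (F3) gives $h(e)>h(\beta_\nu)\geq h_0+3\eps S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reduction}(a)]
Fix $b\leq B$. For $1\leq\ell\leq j_b$, let $y_\ell$ minimize $h$ among the entrances on level $\ell$ of block $b$. Let $y_{j_b+1}$ minimize $h$ on the collector of this block.

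Let $\ell\leq j_b$. All outside neighbours of the union of $A_{b-1}$ and the levels before $\ell$ are entrances on level $\ell$. By (F2), $h\geq h(y_\ell)$ on this union. Lemma \ref{lem:gadget} thus applies to the gadget with entrance $y_\ell$, and yields $h(y_\ell)\geq h(y_{\ell+1})+\eps S_b$. Moreover, $y_1=o_{b-1}$, and $h(y_{j_b+1})\geq h(o_b)$ by (F2). Summing over $\ell$ and $b$, we obtain
\begin{equation}\label{eq:hit-lower}
h(o_0)\geq\eps T\sum_{b=1}^Bj_b/\omega(j_b).
\end{equation}
By \eqref{eq:pinsker}, from any starting vertex the chain is in block $B+1$ at time $\tau_{\dd}(P)$ with probability at least $\frac12-\frac1{2\sqrt2}>\frac17$. A chain started at $o_0$ must enter this block through $o_B$. Therefore
\begin{equation}\label{eq:hit-upper}
h(o_0)\leq7\tau_{\dd}(P),
\end{equation}
and the claim follows.
\end{proof}

\subsection{Completeness}

Fix a satisfying assignment, and choose one true occurrence in each clause. In every gadget, delete the following edges:
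\begin{itemize}
\item on each true rail, all edges except the edges $u_\sigma u'_\sigma$ and the edge from $\alpha_i$ to the spare vertex;
\item the wire edge at $u_\sigma$, for each occurrence $\sigma$ that was not chosen;
\item the wire edge at $u'_\sigma$, for each false occurrence $\sigma$.
\end{itemize}
The gadget splits into two trees. The \emph{main piece} consists of the false rails, the remaining spare vertices, and the outlet. It contains the entrance and is attached to the main exit. The \emph{side piece} contains everything else and is attached to the side exit. In particular, each clause part reaches the drain through the vertices $u_\sigma,u'_\sigma$ of its chosen occurrence.

What remains of $G$ is therefore a spanning tree $H$, which we root at $o_B$. Let $P\in\cM(G)$ give weight $1/6$ to the edges of $H$ and weight $0$ to the other edges. Its diagonal entries are at least $1/2$, so it is positive semidefinite.

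\begin{lemma}\label{lem:hitting}
For $b\leq B$, the expected time to hit $o_b$ from any $y\in A_b$ is $O(S_b)$. Moreover, $\gamma(P)\gtrsim1/T$.
\end{lemma}

\begin{proof}
The \emph{load} of an edge of $H$ is the number of vertices that it separates from the root. By (F1), the expected time to cross an edge towards the root is six times its load. So we need to sum the loads along the path in $H$ from $y$ to $o_b$.

Inside a trap the loads grow geometrically, and they sum to $O(n)$. The short edges contribute at most $4^Jn$. Both contributions are $O(S_b)$, by \eqref{eq:params} and \eqref{eq:sizes}.

The path uses wires only if $y$ lies in the side piece of a gadget $\Gamma(M,S)$, where $S\leq S_b$. It then meets at most six wires, all in this gadget. An edge of one of these wires separates from the root at most four traps, eight wires, and three other vertices, so its load is $O(M)$. The wires thus contribute $O(S_b)$.

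It remains to treat the outlets. Within a block $b'\leq b$, those used by the path belong to a sequence of gadgets on consecutive levels, each attached at the main exit of the previous one. Extend this sequence backwards within the block as far as possible, say to level $\ell_0+1$. Then either $\ell_0=0$, or the first gadget is attached at the side exit of a gadget on level $\ell_0$. The main pieces in the sequence have $O(mJ+\sum_\ell2^{-\ell}M_1)=O(M_1)$ vertices in total. Any other vertex that one of these outlets separates from the root lies in $A_{b'-1}$ if $\ell_0=0$, and in that gadget on level $\ell_0$ otherwise. In both cases, the loads are $O(m2^{\ell_0}M_{b'})$. The outlet on level $\ell>\ell_0$ has at most $2S_{b'}/(m2^\ell M_{b'})$ edges, and so contributes $O(2^{\ell_0-\ell}S_{b'})$. The total for block $b'$ is $O(S_{b'})$. Since either $B=1$ or $S_{b'+1}=4S_{b'}$ for all $b'<B$, these totals sum to $O(S_b)$.

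This proves the first assertion. From block $B+1$, the expected time to hit $o_B$ is $O(n)$. Hence the expected hitting time $h$ of $o_B$ satisfies $\max h\lesssim T$. Let $Q$ be $P$ with the row and column of $o_B$ removed. Then $Qh=h-1\leq(1-1/\max h)h$, so the spectral radius of $Q$ is at most $1-1/\max h$. By interlacing, the same bound holds for the second largest eigenvalue of $P$. As $P$ is positive semidefinite, $\gamma(P)\gtrsim1/T$.
\end{proof}

The next lemma is an instance of the standard bound on return probabilities in terms of resistance (cf.\ \cite{BCK}). Set $j_{B+1}:=0$.

\begin{lemma}\label{lem:return}
If $y$ lies in block $b\leq B+1$ and $t\geq T$, then
\[
\sum_{s<t}P^s(y,y)\lesssim t/M_b\qquad\text{and}\qquad\|k_T^y\|_2\lesssim2^{8j_b}.
\]
\end{lemma}

\begin{proof}
The path in $H$ from $y$ to any vertex of block $B+1$ has $O(J)$ edges in traps and in block $B+1$, at most $4^J$ short edges, and $O(T/M_b)$ wire edges. It has at most $\sum_{b'\geq b}\sum_{\ell\geq1}2T/(2^\ell M_{b'})\lesssim T/M_b$ outlet edges. Since $4^J\leq T/M_b$, all such paths have length at most some $R\lesssim T/M_b$.

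Define $g(z):=\sum_{s\geq0}(1-1/t)^sP^s(y,z)$. Its values sum to $t$, so some vertex $z$ of block $B+1$ has $g(z)\leq2t/n$. The vector $(I-(1-1/t)P)g$ is the indicator of $y$. Using positive semidefiniteness, and then Cauchy--Schwarz along the path from $y$ to $z$, we get
\[
g(y)\geq g^{\mathsf T}(I-P)g=\frac16\sum_{uv\in E(H)}(g(u)-g(v))^2\geq\frac{(g(y)-g(z))^2}{6R}.
\]
Thus $g(y)\leq6R+2g(z)\lesssim t/M_b$, which gives the first bound. As $P^s(y,y)$ is non-increasing in $s$, it follows that $\|k_T^y\|_2^2=nP^{2T}(y,y)\lesssim n/M_b\lesssim2^{16j_b}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reduction}(b)]
Fix a starting vertex $x$ and a large integer $K$. The constant $c>0$ and the implied constants below do not depend on $K$. For $b\leq B$, let $q_b(s)$ be the probability that at time $s$ the chain is in block $b$ and has never visited $o_b$. Let $r_b(s)$ be the probability that it is in block $b$ and has visited $o_b$.

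If $x\notin A_b$, then $q_b(s)=0$. Otherwise, the chain stays in $A_b$ until it hits $o_b$, and we apply Lemma \ref{lem:hitting} and Markov's inequality on successive time intervals of length $O(S_b)$. Since $T/S_b=\omega(j_b)$, this gives
\begin{equation}\label{eq:q}
q_b(s)\leq e^{-cK\omega(j_b)}\qquad\text{for }s\geq KT.
\end{equation}

To bound $r_b$, restart the chain at its first visit to $o_b$. We have $P^s(o_b,y)=P^s(y,o_b)$, and the expected number of visits to $o_b$ before a given time is largest when the chain starts there. As $o_b$ lies in block $b+1$, Lemma \ref{lem:return} and \eqref{eq:sizes} yield
\[
\sum_{s<2KT}r_b(s)\leq\sum_{y\in A_b}\sum_{s<2KT}P^s(y,o_b)\leq|A_b|\sum_{s<2KT}P^s(o_b,o_b)\lesssim KT\,2^{-9j_b}.
\]
By averaging, there is an integer $s\in[KT,2KT)$ with $\sum_b2^{8j_b}r_b(s)\lesssim1$. Fix this $s$, and write $q_b=q_b(s)$ and $q=\sum_bq_b$. By \eqref{eq:q}, $q\leq1/2$ when $K$ is large.

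Condition on the trajectory up to time $s$, and run the chain for $T$ more steps. By Lemma \ref{lem:return} and the choice of $s$,
\[
k^x_{s+T}=(1-q)f_0+\sum_{b=1}^Bq_bf_b,
\]
where $f_0,\dots,f_B$ are densities with $\|f_0\|_2\lesssim1$ and $\|f_b\|_2\lesssim2^{8j_b}$ for $b\geq 1$. Now apply $P^{KT}$. This does not increase any of these norms, and $\|P^{KT}f_0-1\|_2\lesssim e^{-cK}$ by Lemma \ref{lem:hitting}. Recall that $\Ent(f)\leq\log\|f\|_2^2$ for every density $f$. By convexity, $k:=k^x_{s+T+KT}$ satisfies
\[
\|k-1\|_1\lesssim e^{-cK}+\sum_bq_b,\qquad
\Ent(k)\lesssim e^{-cK}+\sum_bq_bj_b,\qquad
\|k-1\|_2\lesssim e^{-cK}+\sum_bq_b2^{8j_b}.
\]
For $\dd=\TV$, $\Ent$, and $\infty$, use the first, second, and third bound, respectively. By \eqref{eq:q} and the definition of $\omega$, the relevant bound tends to zero as $K\to\infty$, uniformly in $x$, $m$, and $B$. So for an absolute constant $K$, it is at most $1/4$. By monotonicity the same holds at time $(3K+1)T$, for every $x$. Together with \eqref{eq:double} in the case $\dd=\infty$, this shows that $\tau_{\dd}(P)\lesssim T$.
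\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hard}]
Apply Proposition \ref{prop:reduction} to the formulas of Theorem \ref{thm:pcp}. For $\dd\in\{\TV,\Ent\}$, take $B=1$. Then $J=O(\log m)$, so the reduction runs in polynomial time, and the two cases are separated by a factor $\Omega(J/\omega(J))=\Omega(\rho_{\dd}(n))$. This proves (a) and (b).

For $\dd=\infty$, the two cases are separated by a factor $\Omega(B)$. The reduction runs in polynomial time for each fixed $B$, which gives the first assertion of (c). For the second, take $B=1+\lceil\log_4\lceil\log_2(100m)\rceil\rceil$. Then $J\asymp(\log m)^2$, so $n=m^{O(\log m)}$ and $B\gtrsim\log\log n$.

Finally, suppose that an algorithm returns a chain rather than an estimate. We can compute $h(o_0)$ for this chain by solving a linear system. If the chain is within the stated factor of optimal, then \eqref{eq:hit-lower} and \eqref{eq:hit-upper} show that this number distinguishes the two cases.
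\end{proof}

\end{document}
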